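# The critical Ising model on Riemann surfaces: partition function, spin correlations and universality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the asymptotics of the partition function and of all spin correlations of the critical Ising model on closed flat surfaces of arbitrary genus with conical singularities. The limits are those predicted by conformal field theory. They include the conformal anomaly with central charge 1/2, the ζ-regularized determinant and the sum of theta functions. The theorem holds for every critical doubly periodic planar ferromagnet, with arbitrary planar modifications of the lattice at the cone points.

## 1. Introduction

### 1.1. Setting

Let $G\subset\mathbb C$ be a connected, locally finite, doubly periodic plane graph without loops or bridges, whose faces are bounded discs. Spins live on the **faces** of $G$. The couplings $J_e>0$ are periodic and critical. No isoradiality or symmetry is assumed.

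The Kac–Ward determinant of this model vanishes at a single quasi-momentum, with definite Hessian (§1.4). We apply a linear map that makes the Hessian isotropic. Let $\Gamma$ be a group of orientation-preserving isometries of the weighted graph whose translations form a lattice $\Lambda$. We normalize $\mathbb C/\Lambda$ to have area 1 and put the origin at the centre of a rotation of maximal order.

A **lattice surface** is a closed connected oriented flat surface with finitely many *tips* $p_i$ of cone angles $2\pi\beta_i$ ($\beta_i=1$ is allowed), together with:

* an atlas of isometric charts off the tips, with transition maps in $\Gamma$, in which the tips have positions in $\mathbb Q\Lambda$;
* a loopless graph with positive couplings and disc faces, equal to the pull-back of $(G,J)$ outside fixed discs (*cores*) around the tips.

Inside the cores the graph is arbitrary. The isomorphism class of a core is called a **defect**. Each defect extends to a graph on an infinite cone, its *model*.

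Any surface glued from squares or equilateral triangles gives examples by subdivision. For arbitrary $G$, take translation surfaces with relative periods in $\Lambda$. Every Riemann surface of positive genus is a scaling limit of these.

For faces $\mathbf v=(v_1,\dots,v_n)$, with $n\ge0$ even, put
$$Z(X;\mathbf v)=\sum_\sigma\sigma_{v_1}\cdots\sigma_{v_n}\exp\sum_eJ_e\sigma_{e_+}\sigma_{e_-},$$
where $e_\pm$ are the faces adjacent to $e$.

We now define the continuum quantities. Let $X$ have genus $g$, normalized abelian differentials $\omega$, period matrix $\Omega$ and prime form $E$. We evaluate $|E|$ in isometric charts. Fix lifts of points $v_j\in X$ to the universal cover. For each of the $4^g$ half-integer characteristics $\delta$, put
$$F_\delta(X;\mathbf v)=\Bigg(2^{-n/2}\sum_{\substack{\epsilon\in\{\pm1\}^n\\ \sum\epsilon_j=0}}|\theta[\delta](z_\epsilon)|^2\prod_{i<j}|E(v_i,v_j)|^{\epsilon_i\epsilon_j/2}\Bigg)^{1/2},\qquad z_\epsilon=\frac12\sum_j\epsilon_j\int^{v_j}\omega .$$
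Thus $F_\delta(X;\emptyset)=|\theta[\delta](0)|$. In genus zero, $\theta=\det\operatorname{Im}\Omega=1$.

For each angle, fix a smooth rotationally symmetric conformal rounding of the cone within distance 1 of its tip. Let $X_r$ be $X$ with its tips rounded in this way at scale $r$. Put
$$\mathcal Q(X_r)=\Big(\frac{\det'_\zeta\Delta_{X_r}}{\operatorname{Area}(X_r)\det\operatorname{Im}\Omega}\Big)^{-1/4},\qquad \mathcal Q(X)=r^{\frac1{24}\sum_i(\beta_i-1)^2/\beta_i}\,\mathcal Q(X_r).$$
By Polyakov's formula, $\mathcal Q(X)$ is independent of small $r$, and
$$\mathcal Q(NX)=N^\nu\mathcal Q(X),\qquad \nu=\frac1{24}\sum_i\Big(\frac1{\beta_i}-\beta_i\Big).$$

We write $X_N/N\to X$ if the rescaled metrics converge smoothly under diffeomorphisms that are isometric near the tips.

### 1.2. Results

**Theorem 1.** *There are a constant $\mathsf f$, a constant $C_v>0$ for each $\Gamma$-orbit of faces, and a constant $C_{\mathfrak d}>0$ for each list $\mathfrak d$ of defects, with the following property. Let $X_N$ be lattice surfaces with defects $\mathfrak d$ and $X_N/N\to X$. Let $n\ge0$ be even, and let faces $v_j^N$ converge to distinct points $v_j\in X$ that are not tips. Then*
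$$Z(X_N;\mathbf v^N)\sim C_{\mathfrak d}\,e^{\mathsf f\operatorname{Area}(X_N)}\,N^{\nu}\,\mathcal Q(X)\prod_{j=1}^n\big(C_{v_j^N}N^{-1/8}\big)\sum_\delta F_\delta(X;\mathbf v).$$
*In particular,*
$$\mathbb E_{X_N}[\sigma_{v^N_1}\cdots\sigma_{v^N_n}]\sim\prod_j\big(C_{v_j^N}N^{-1/8}\big)\,\frac{\sum_\delta F_\delta(X;\mathbf v)}{\sum_\delta|\theta[\delta](0)|}.$$

**Corollary 2.** *For every critical doubly periodic planar Ising model, if $v_j^N/N\to z_j$ with distinct $z_j\in\mathbb C$, then in infinite volume*
$$\mathbb E[\sigma_{v^N_1}\cdots\sigma_{v^N_n}]\sim\prod_j\big(C_{v_j^N}N^{-1/8}\big)\Big(2^{-n/2}\sum_{\sum\epsilon_j=0}\ \prod_{i<j}|z_i-z_j|^{\epsilon_i\epsilon_j/2}\Big)^{1/2}.$$
*In particular, $\mathbb E[\sigma_v\sigma_{v'}]\sim C_vC_{v'}|v-v'|^{-1/4}$.*

### 1.3. Previous results and what is new

These formulas were predicted in physics. The exponent $\nu$ is due to Cardy and Peschel [CP]. The theta-function expressions come from bosonization [DSZ, ABMNV, DVV].

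*Correlations.* Chelkak, Hongler and Izyurov proved convergence for square-lattice planar domains [CHI1, CHI2]. Chelkak, Izyurov and Mahfouf treated isoradial graphs [CIM]. Bayraktaroglu and Izyurov treated the square-lattice torus [BI]. They left higher genus open, naming conical singularities and degenerate spin structures as obstacles. For more general planar graphs, Chelkak and Wei [CW, §1.1] note that convergence of loop ensembles gives, following Camia and Feng, convergence of correlations normalized by one-arm probabilities. That does not give a pure power law. The preprint [OAI] treats weak non-integrable perturbations of the square lattice in planar geometry.

*Partition functions.* The torus is understood [FF, KSW, Ci2]. In genus two, Costa-Santos and McCoy found the theta functions numerically [CM]. Cimasoni proposed, informally, that Kac–Ward determinants discretize analytic torsion [Ci1, §4.4]. Rigorous higher-genus results exist for discrete Laplacians [Fi, IK] and dimer height functions [Ba].

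To my knowledge, Theorem 1 is the first proof of either Ising formula in genus $g\ge2$, and of the anomaly exponent for the Ising model on closed conical surfaces. Both are new already for the square lattice. The exact normalization $C_vN^{-1/8}$ for general periodic weights is new already in the plane. We do not treat boundaries or energy insertions.

*Method.* The quantity $Z$ is a sum of $4^g$ Pfaffians. We treat tips and spins alike as point defects, and a maximum principle identifies the boundary condition each imposes on the continuum Dirac operator (§§2–4). This gives spectral convergence at a polynomial rate, whether or not zero modes are present (§5), and hence determinant asymptotics (§6). We then evaluate the limit (§7) and determine the signs of the Pfaffians (§8).

Several ideas are borrowed:

* the function $H$ and its maximum principle, from [Sm, Ch];
* weighted estimates on cones, from [LM];
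* the comparison of resolvents on different Hilbert spaces, from [Po];
* the splitting of a determinant into local and low-energy parts, from [IK];
* the comparison of determinants through Krein's formula, from [HK].

### 1.4. Results used

Besides standard operator theory, Riemann surface theory and correlation inequalities, we use three facts.

**(A) The spectral curve.** At criticality, the Kac–Ward determinant $P(z,w)$ of $G/\Lambda$ vanishes on $|z|=|w|=1$ only at $(1,1)$, and its Hessian there is definite. The location of the zero, invariance under duality and the Harnack property are proved in [CD]. The zero is singular because $P(z,w)=P(z^{-1},w^{-1})$, and singularities of Harnack curves are isolated real nodes [MR].

**(B) Circuits** [Ch, Corollary 1.4]. In the FK representation, a large annulus of fixed shape with free boundary conditions contains an open circuit with probability bounded below.

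Consider an even number of spins in a disc of radius $r\geq1$, and a concentric disc of radius $R$. Conditioning on the outermost open circuit gives
$$\big(1-C(r/R)^c\big)\,\mathbb E^+_R[\sigma\cdots\sigma]\le\mathbb E^{\rm free}_R[\sigma\cdots\sigma]\le\mathbb E^+_R[\sigma\cdots\sigma].\tag{1.1}$$
By Griffiths' inequalities, the correlation on any graph containing the larger disc lies between the last two quantities.

**(C) Bosonization on smooth surfaces** [ABMNV, Fay]. Let $X_r$ have a smooth conformal metric. Let $L$ be the product of a spin bundle and a flat unitary line bundle, with the product metric multiplied by $e^{2\varphi}$ for a smooth $\varphi$. If $H^0(L)=0$, then
$$\det{}_\zeta(4\bar\partial_L^*\bar\partial_L)=c_g\,\mathcal Q(X_r)^2\,\|\theta\|^2(L)\,\exp\Big(-\frac1{2\pi}\int|\nabla\varphi|^2\Big).\tag{1.2}$$
Here $\|\theta\|^2(L)=e^{-2\pi Q(z)}|\theta[\delta](z)|^2$ when $L$ is the spin bundle $\delta$ twisted by the point $z$ of the Jacobian, and $Q(z)=\operatorname{Im}z^{\mathsf T}(\operatorname{Im}\Omega)^{-1}\operatorname{Im}z$. This is the spin-1/2 bosonization formula combined with the anomaly formula.

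## 2. Pfaffians and a maximum principle

Put $x_e=e^{-2J_e}\in(0,1)$. At each vertex choose a corner, the *cilium*, and number the half-edges $h_1,\dots,h_d$ counterclockwise from it. An *orientation* is a choice of signs $s_h$ with $s_{h'}=-s_h$ for the two halves $h,h'$ of each edge $e$. Define a real antisymmetric matrix on half-edges by
$$A_{h_ih_j}=\operatorname{sign}(j-i),\qquad A_{hh'}=s_h/x_e,$$
with all other entries zero. This is the real form of the Kac–Ward matrix [CCK].

For a face $v$, put
$$\operatorname{sgn}_s(v)=-(-1)^{\#\{\text{cilia in }v\}}\prod_{h:\ v\text{ is on the right of }h}s_h .$$
Call $v$ **marked** if this sign is $-1$.

**Lemma 3.** *We have $\operatorname{Pf}A=\pm W_s\prod_ex_e^{-1}$, where*
$$W_s=\sum_{P\text{ even subgraph}}\operatorname{sgn}_s(P)\prod_{e\in P}x_e$$
*for certain signs $\operatorname{sgn}_s(P)$. Reversing $s$ on $e$ flips the signs of those $P$ that contain $e$. If $P$ is the boundary of a set $F$ of faces, then $\operatorname{sgn}_s(P)=\prod_{v\in F}\operatorname{sgn}_s(v)$.*

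*Proof.* Expand the Pfaffian over matchings, and let $P$ be the set of edges whose halves are not matched together. At each vertex the remaining matchings sum to $\operatorname{Pf}(\operatorname{sign}(j-i))=1$. This equals the contribution of any one non-crossing matching. Choosing such matchings splits $P$ into loops. Each loop contributes minus the product of the signs of the entries of $A$ along it. This proves the first two assertions.

If $P=\partial F$, match the two sides of each maximal sector of $F$. The loops are then the $m$ boundary components of an orientable surface with faces $F$. Suppose it has $e_0$ interior edges and $v_0$ interior vertices. In the product of the face signs, each interior edge and each interior vertex contributes $-1$. Hence
$$\operatorname{sgn}_s(P)=(-1)^{m+|F|+e_0+v_0}\prod_{v\in F}\operatorname{sgn}_s(v).$$
The exponent is even, since the Euler characteristic $|F|-e_0+v_0$ has the parity of $m$. ∎

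Taking all faces for $F$ shows that the number of marked faces is even. By reversing edges along dual paths, we can mark any even set.

Orientations with the same marked faces differ by a cocycle. A coboundary conjugates $A$ by a diagonal sign matrix. So does moving a cilium across an edge while reversing that edge. We call these operations *gauge changes*. There are thus $4^g$ classes $s$ with marked faces $\mathbf v$. Averaging over them removes the subgraphs that are not boundaries, so the low-temperature expansion gives
$$Z(X;\mathbf v)=\sum_sZ_s,\qquad Z_s=2\cdot4^{-g}e^{\sum_eJ_e}\,W_s.\tag{2.1}$$

Now let $u$ be a real solution of $Au=0$ on a simply connected region. At each vertex define the *corner values*
$$\xi_k=\sum_{j>k}u_{h_j}-\sum_{j\le k}u_{h_j},\qquad 0\le k\le d.$$
Then $\xi_d=-\xi_0$ and $u_{h_i}=(\xi_{i-1}-\xi_i)/2$.

For $h=h_i$ write $(a,b)=(\xi_{i-1},\xi_i)$, and write $(a',b')$ for the corresponding pair at $h'$. The corners $a,b'$ lie in the face to the right of $h$. The equations at $h$ and $h'$ read
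$$a'-b'=-s_hx_e(a+b),\qquad a'+b'=s_h(a-b)/x_e.\tag{2.2}$$
Their product gives $a^2-b'^2=b^2-a'^2$. We can therefore define a function $H=H_u$ on faces and vertices by
$$H(v)-H(w)=\xi^2$$
for each corner, of value $\xi$, between a face $v$ and a vertex $w$. Across $h$,
$$H(v_{\rm left})-H(v_{\rm right})=b^2-a^2=4u_hA_{hh'}u_{h'}.\tag{2.3}$$
Call faces or vertices *neighbours* if they are incident to a common edge.

**Lemma 4.** *Suppose $H$ has a weak local extremum at a face or vertex. Then all corner values there vanish, and $H$ takes the same value at all its neighbours. The only possible exception is a maximum at a marked face all of whose corner values are nonzero.*

*Proof.* If all corner values at a face or vertex vanish, then by (2.2) so do all four values on each incident edge. It therefore suffices to prove the vanishing. This is immediate for a maximum at a vertex or a minimum at a face.

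For adjacent vertices, (2.2) gives
$$H(w')-H(w)=\tfrac14(1-x_e^2)\big((a+b)^2-x_e^{-2}(a-b)^2\big).$$
At a minimum $w$, consecutive corner values are therefore both zero or of the same strict sign. Since $\xi_d=-\xi_0$, all are zero.

At a maximum $v$, (2.3) gives $|b|\le|a|$ on each half-edge with $v$ on its right. By (2.2),
$$2s_hb'=(x_e^{-1}+x_e)a-(x_e^{-1}-x_e)b,$$
so $\operatorname{sign}b'=s_h\operatorname{sign}a$. The value $a$ on the next half-edge around $v$ is $b'$, or $-b'$ at a cilium. Going once around $v$, we find that either all corner values vanish, or none does and $\operatorname{sgn}_s(v)=-1$. ∎

## 3. The periodic operator

Choose periodic cilia and a periodic orientation of $G$ without marked faces. This is possible by the parity count above, applied to $G/\Lambda$. Let $V$ be the space of real periodic functions on half-edges, with the $\ell^2$ norm over one period. Let $p(h)$ be the position of the vertex of $h$. The Bloch matrix is
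$$\hat A(k)=e^{-ik\cdot p}Ae^{ik\cdot p}\big|_{V\otimes\mathbb C}=A_0+i(k_1B_1+k_2B_2)+O(|k|^2),$$
with $A_0$ real antisymmetric and $B_j$ real symmetric. After changing $s$ by a cocycle, (A) says that $\det\hat A$ vanishes only at $k=0$ modulo the dual lattice, and
$$\det\hat A(k)=c|k|^2+O(|k|^3),\qquad c\ne0.\tag{3.1}$$

The space $V_0=\ker A_0$ is nonzero and of even dimension, so (3.1) forces $\dim V_0=2$. By a Schur complement, the form $k_1B_1+k_2B_2$ restricted to $V_0$ has determinant $c'|k|^2$. Here $c'<0$, since $k$ can be deformed to $-k$ through nondegenerate forms.

Thus $B_1,B_2$ restrict to orthogonal vectors of equal negative norm in the Lorentzian space of binary quadratic forms. The group $GL_2(\mathbb R)$ is transitive on such pairs. Hence there is a real-linear isomorphism $\Phi:\mathbb C\to V_0$ with
$$\langle\Phi f',(k_1B_1+k_2B_2)\Phi f\rangle=\operatorname{Re}\big((k_1+ik_2)ff'\big).\tag{3.2}$$
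For $u=\Phi f$, the mean of the current $u_hA_{hh'}u_{h'}$ is proportional to $(\langle u,B_ju\rangle)_j=(\operatorname{Re}f^2,-\operatorname{Im}f^2)$. So (2.3) gives, up to an additive constant,
$$H_{\Phi f}=c_0\operatorname{Im}(f^2z)+q(f).\tag{3.3}$$
Here $c_0\neq0$ is real, and $q(f)$ is periodic, of mean zero and quadratic in $f$.

An element of $\Gamma$, followed by a gauge change, preserves $A$. The gauge change is periodic because the zero of $\det\hat A$ is unique. By (3.3), pull-back by a rotation of angle $\alpha$ acts on $f$ by $\pm e^{i\alpha/2}$. Consequently, on a lattice surface or model, an orientation $s$ defines a flat line bundle $S$ with $S^2=K$, the canonical bundle, away from the tips and marked faces. Changing $s$ by a cocycle twists $S$ by that cocycle.

**Normalization.** If $\Gamma$ contains a nontrivial rotation, it acts orthogonally on $V_0$, so $\Phi$ is a multiple of an isometry. Otherwise $\Gamma=\Lambda$. In either case there is an invertible matrix $M$ such that $M^{-1}\Phi$ is an isometry. It is scalar in the first case and has one block per period in the second.

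From now on replace $A$, $\Phi$, $H_u$ by $M^{\mathsf T}AM$, $M^{-1}\Phi$, $H_{Mu}$. On surfaces and models, take $M=1$ near the cores and marked faces. Formulas (3.1)–(3.3) are preserved.

Call a quantity *extensive* if it is a constant times the area plus a sum of constants depending on the individual defects. The charts define a branched covering $X\to\mathbb C/\Gamma$. So the number of half-edges of each $\Gamma$-type outside the cores is extensive. Therefore
$$|Z_s|=2\cdot 4^{-g}\,e^{\text{extensive}}\det(A^{\mathsf T}A)^{1/4}.\tag{3.4}$$

By (3.2), the continuum operator is the real-linear Dirac operator
$$\mathcal Af=\Phi^*(B_1\partial_1+B_2\partial_2)\Phi f=2\,\overline{\bar\partial f}.$$
It acts on sections of $S$, with inner product $\operatorname{Re}\int\bar ff'$.

Fix a smooth compactly supported function $\chi$, invariant under the rotations of $\Gamma$ about the origin, with $\sum_{\lambda\in\Lambda}\chi(z-\lambda)=1$. For a lattice function $u$, define $U:\mathbb C\to V$ and the interpolation $Iu$ by
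$$U(z)_h=\sum_{\tilde h\in h+\Lambda}\chi(z-p(\tilde h))\,u_{\tilde h},\qquad Iu=\Phi^*U.$$
The map $I$ is bounded, of finite range and equivariant. It is therefore defined on surfaces away from the defects.

**Lemma 5.** *For a disc $B$ of large radius $r$, put $e_B(u)=\|Au\|_{2B}+r^{-1}\|u\|_{2B}$. Then*
$$\|u-I^*Iu\|_B\lesssim e_B(u),\qquad\|f-II^*f\|_B\lesssim\|\nabla f\|_{2B},$$
$$|\langle\mathcal AIu-IAu,\phi\rangle|\lesssim e_B(u)\|\nabla\phi\|\qquad(\phi\in H^1_0(B)).$$

*Proof.* Let $\nabla u$ denote the differences of $u$ along generators of $\Lambda$. The least singular value of $\hat A(k)$ is $\gtrsim|k|$, so $\|\nabla u\|\lesssim\|Au\|$ on the plane. A cutoff gives $\|\nabla u\|_{\frac32B}\lesssim e_B(u)$.

On any bounded patch, $u$ is within $O(|Au|+|\nabla u|)$ of an element of $V_0$. Here and below, pointwise bounds are maxima over a bounded neighbourhood. The operator $1-I^*I$ kills $V_0$, which gives the first estimate. The second follows from Poincaré's inequality, since $1-II^*$ kills constants.

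Since $\sum_\lambda\nabla\chi(z-\lambda)=0$, we have $|\nabla U|\lesssim|\nabla u|$. The $V$-valued interpolation of $Au$ is exactly
$$\sum_{\tilde h}A_{h\tilde h}U(z+p(\tilde h)-p(h))_{\tilde h}.$$
By Taylor's formula this equals $A_0U+B_1\partial_1U+B_2\partial_2U+\operatorname{div}O(|\nabla u|)$. To one order less it equals $A_0U+O(|\nabla u|)$, whence $U-\Phi Iu=O(|Au|+|\nabla u|)$. Applying $\Phi^*$ to the first expansion gives
$$IAu=\mathcal AIu+\operatorname{div}O(|Au|+|\nabla u|).$$
This proves the third estimate. ∎

From now on a marked face is also regarded as a defect, with $\beta=1$ and a tip at a nearby rational point. More generally, a *marked defect* is any defect with $\beta=1$ and exactly one marked face.

Let $r$ denote the distance to the tips. On the lattice we truncate it below at 1. Away from the cores, take a cover by discs $B$ of radius comparable to $r$, whose doubles are Euclidean and have bounded overlap. A partition of unity gives, for $\phi$ supported away from the cores,
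$$|\langle\mathcal AIu-IAu,\phi\rangle|\lesssim\sum_Be_B(u)\big(\|\nabla\phi\|_B+\|\phi/r\|_B\big).\tag{3.5}$$

## 4. One defect

Work on the model of one defect, with a flat coordinate $z$ centred at the tip. The exponents $m$ for which $z^m$ is a section of $S$ form one of two sets:
$$\text{type NS: }\ m\in-\tfrac12+\beta^{-1}(\mathbb Z+\tfrac12),\qquad\text{type R: }\ m\in-\tfrac12+\beta^{-1}\mathbb Z.$$
In type NS, the bundle $S$ extends across the tip as a spin bundle, using the uniformizer $z^{1/\beta}$.

Fix $0<\kappa<1/4$ with $\kappa<1/(2\beta)$ for all angles under consideration, and put $b=\frac12+\kappa$. Define
$$\mathcal N=\{Y:AY=0,\ r^{-b}Y\in\ell^2\}.$$

**Lemma 6.**

1. *For every finitely supported $u$ there is $Y\in\mathcal N$ with $\|r^{-b}(u-Y)\|\lesssim\|r^{1-b}Au\|$.*
2. *Outside the core, every $Y\in\mathcal N$ has the form $\Phi(cz^{-1/2})+Y'$ with $r^{b-1}Y'\in\ell^2$. In type NS, $c=0$.*
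3. *In type R, some $Y\in\mathcal N$ has $c\ne0$.*

*Proof.* For $a\in\{b,1-b\}$, let $\|\cdot\|_{*,a}$ be the norm dual to $\|r^{a-1}\phi\|+\|r^a\nabla\phi\|$ on the punctured cone.

Pass to the cylinder with coordinates $(\log r,\arg z)$ and take Fourier transforms. Up to complex conjugation, $\mathcal A$ acting on $r^aL^2$ becomes multiplication by $i\xi+a-1-m$, with $\xi\in\mathbb R$ and $m$ as above. This multiplier never vanishes. So $\mathcal A$ is an isomorphism from $r^aL^2$ onto the space with norm $\|\cdot\|_{*,a}$, which is a weighted $H^{-1}$ space of the cylinder. If a right-hand side belongs to both spaces, a contour shift shows that the two solutions differ by $cz^{-1/2}$. In type NS they coincide.

Suppose $r^{-b}u$ and $r^{1-b}Au$ lie in $\ell^2$. Let $\eta$ be a cutoff equal to 0 for $r<R$ and to 1 for $r>2R$. By (3.5),
$$\|\mathcal A(\eta Iu)\|_{*,a}\lesssim\|r^{1-a}Au\|+\|r^{-1-a}u\|_{r>R/2}+C_R\|u\|_{r<4R}.\tag{4.1}$$
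Take $a=b$, invert $\mathcal A$, and recover $u$ from $Iu$ by Lemma 5. The middle term is at most $2R^{-1}\|r^{-b}u\|$, so for large $R$ it can be absorbed. We obtain
$$\|r^{-b}u\|\lesssim\|r^{1-b}Au\|+\|u\|_{r<4R}.$$
The last term involves finitely many coordinates. Thus $A$, between these weighted spaces, has finite-dimensional kernel and closed range. This proves (1).

For $u=Y\in\mathcal N$, the right side of (4.1) is also finite for $a=1-b$. Hence $\eta IY-cz^{-1/2}\in r^{1-b}L^2$ for some $c$. Lemma 5 gives (2).

For (3), let $f=z^{-1/2}$. Since $\mathcal Af=0$, the vector $(B_1\partial_1+B_2\partial_2)\Phi f$ is orthogonal to $V_0$. Sample the corrected function
$$\Phi f-A_0^{-1}(B_1\partial_1+B_2\partial_2)\Phi f$$
on the lattice, and cut it off near the core. The result $Y_0$ satisfies $AY_0=O(r^{-5/2})$.

Suppose every $Y\in\mathcal N$ has $c=0$. Then $\sum r^{-3/2}|Y|<\infty$, which justifies summation by parts and gives $\langle AY_0,Y\rangle=0$. By (1), $|\langle AY_0,u\rangle|\lesssim\|r^{1-b}Au\|$ for finitely supported $u$. The Riesz theorem gives $Y'$ with $r^{b-1}Y'\in\ell^2$ and $\langle AY_0,u\rangle=\langle Y',Au\rangle$. Then $Y_0+Y'\in\mathcal N$ has $c=1$, a contradiction. ∎

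Let $\mathfrak l$ be the real line $\{c:\operatorname{Re}c^2=0,\ c_0\operatorname{Im}c^2\le0\}$. It does not depend on the defect.

**Proposition 7.** *An unmarked defect has type NS and $\mathcal N=0$. A marked defect has type R, and $\mathcal N$ is spanned by one solution, with $c\in\mathfrak l\setminus\{0\}$.*

*Proof.* Let $Y=\Phi(cz^{-1/2})+Y'\in\mathcal N$. By (3.3), the increments between neighbours of
$$H_Y-c_0\operatorname{Im}(c^2\log z)-q(cz^{-1/2})$$
are bounded by a multiple of $\mathsf e=r^{-2}+r^{-1/2}|Y'|+|Y'|^2$. Cauchy–Schwarz gives $\sum\mathsf e/r<\infty$.

Averaging over radii, we find annuli of bounded width and radii tending to infinity on which $\sum\mathsf e\to0$. Averaging over angles, we find a ray along which $\sum\mathsf e<\infty$. Since $H_Y$ is single-valued, it follows that $\operatorname{Re}c^2=0$ and that, on these annuli,
$$H_Y=c_0\operatorname{Im}(c^2)\log r+\text{const}+o(1).\tag{4.2}$$
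The strong minimum principle of Lemma 4 has no exception. It excludes $H_Y\to+\infty$ on the annuli, so $c\in\mathfrak l$.

Suppose now that there is no marked face, or that one corner value at the marked face vanishes. Then the strong maximum principle also holds, so $c=0$. By (4.2) and the two principles, $H_Y$ is constant. Hence $Y=0$.

For an unmarked defect we conclude that $\mathcal N=0$, and Lemma 6(3) shows that the type is NS. Marking a face reverses $s$ along a dual path to infinity, which changes the type to R. In that case, evaluation at one corner of the marked face is injective on $\mathcal N$. Lemma 6(3) finishes the proof. ∎

## 5. Convergence of the spectrum

Fix a list of defects, marked or not, and a constant $K_0$. Call $X$ *regular at scale $N$* if:

* its area is at most $K_0N^2$;
* the balls of radius $N/K_0$ around the tips are disjoint and agree with the models;
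* the ball of radius $\min(r,N)/K_0$ around any other point is Euclidean.

All estimates below are uniform over such surfaces and over $s$. We truncate $r$ above at $N$.

Define the domain of $\mathcal A$ on $X$ as follows. We require $f,\mathcal Af\in L^2$ and, near each tip,
$$f-c_fz^{-1/2}\in r^bL^2,$$
with $c_f\in\mathfrak l$ at marked tips and $c_f=0$ at unmarked tips.

This operator is skew-adjoint. Indeed, by separation of variables as in Lemma 6, any $f$ with $f,\mathcal Af\in L^2$ is a finite sum of modes $z^m$ with $-1<m\le-\frac12$, plus a remainder in $r^bL^2$. Green's formula pairs $z^m$ with $z^{-1-m}$. For $m<-\frac12$, cutoffs of the latter lie in our domain, so the adjoint domain contains no such mode $z^m$. For $m=-\frac12$ the pairing is a multiple of $\operatorname{Re}(cc')$, for which $\mathfrak l$ is its own orthogonal complement.

Put $|||f|||=\|f\|+N\|\mathcal Af\|$ and $|||u|||=\|u\|+N\|Au\|$. If $|||f|||\le1$, the same expansion and scaling give, near each tip,
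$$|c_f|\lesssim N^{-1/2},\qquad\|r^{-b}(f-c_fz^{-1/2})\|\lesssim N^{-b}.\tag{5.1}$$
Together with interior regularity, this gives, for $\rho\le N$,
$$\|f\|_{r<\rho}\lesssim(\rho/N)^{1/2},\qquad\|f/r\|_{r>\rho}+\|\nabla f\|_{r>\rho}\lesssim(\rho N)^{-1/2}.\tag{5.2}$$
So $f$ is within $O((\rho/N)^{1/2})$ of a piecewise constant section on $O((N/\rho)^2)$ cells. The spectrum is therefore discrete, and the singular values $\lambda_1\le\lambda_2\le\cdots$ of $N\mathcal A$ satisfy
$$1+\lambda_k\gtrsim k^{1/4}.\tag{5.3}$$
Let $\lambda_k^N$ be the singular values of $NA$ in increasing order, extended by $+\infty$.

**Proposition 8.** *Uniformly in $k$,*
$$\big|(1+(\lambda_k^N)^2)^{-1}-(1+\lambda_k^2)^{-1}\big|\lesssim N^{-\kappa/2}.$$

*Proof.* Let $|||u|||,|||f|||\le1$. Near each tip, cut $u$ off at distance comparable to $N$ and apply Lemma 6(1). This gives $u=tY+u'$ with $\|r^{-b}u'\|\lesssim N^{-b}$. Here $Y$ is the fixed generator in Proposition 7, or zero at an unmarked tip. At a marked tip, comparing norms where $r\asymp N$ gives $|t|\lesssim N^{-1/2}$. Hence $\|u\|_{r<R}\lesssim(R/N)^{1/2}$ for $1\le R\le N$.

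Set $\rho=\sqrt N$. Summing over dyadic annuli gives
$$\sum_{B\subset\{r\gtrsim\rho\}}e_B(u)^2\lesssim(\rho N)^{-1}.\tag{5.4}$$
By Lemma 6(2) and (5.1), on the annulus $\rho<r<2\rho$ we have
$$\|Iu-c_uz^{-1/2}\|+\|f-c_fz^{-1/2}\|\lesssim(\rho/N)^{1/2}N^{-\kappa/2},\qquad c_u,c_f\in\mathfrak l.\tag{5.5}$$

Let $\eta$ be a radial cutoff rising from 0 to 1 across each such annulus, and put $\mathcal J=\eta I$. Lemma 5, (5.2) and (5.4) give
$$\|u-\mathcal J^*\mathcal Ju\|+\|f-\mathcal J\mathcal J^*f\|\lesssim N^{-1/4}.\tag{5.6}$$
Integration by parts gives
$$\langle\mathcal JAu,f\rangle+\langle\mathcal Ju,\mathcal Af\rangle=\langle IAu-\mathcal AIu,\eta f\rangle-\operatorname{Re}\int2(\bar\partial\eta)(Iu)f.$$
The first term on the right is $O((\rho N)^{-1})$, by (3.5), (5.2) and (5.4). In the second, insert (5.5). The leading term is $\operatorname{Re}(c_uc_f)\int\eta'(r)r^{-1}\,d^2z$, which vanishes because $c_u,c_f\in\mathfrak l$. The error is $O(N^{-1-\kappa/2})$. Thus
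$$N\,|\langle\mathcal JAu,f\rangle+\langle\mathcal Ju,\mathcal Af\rangle|\lesssim N^{-\kappa/2}.$$

Put $R_N=(1+NA)^{-1}$ and $R_\infty=(1+N\mathcal A)^{-1}$. Taking $u$ in the image of the unit ball under $R_N$, and $f$ in that under $R_\infty^*$, we get
$$\|\mathcal JR_N-R_\infty\mathcal J\|\lesssim N^{-\kappa/2}.$$
By (5.6) and min–max, the squared singular values of $\mathcal JR_N$ are within $O(N^{-1/4})$ of those of $R_N$. The same holds for $R_\infty\mathcal J$ and $R_\infty$. The claim follows. ∎

## 6. Convergence of determinants

Write $\operatorname{Det}D=\det_\zeta(D^*D)$, with the convention that it is zero if $D$ has a kernel.

We first recall the locality of heat traces. On a surface regular at scale 1, and for $t\le1$,
$$\operatorname{Tr}e^{-t\mathcal A^*\mathcal A}=\frac{\operatorname{Area}}{2\pi t}+\sum_ik_i(t)+O(e^{-c/t}),\tag{6.1}$$
where $k_i$ depends only on the operator near the $i$th tip. To see this, write $e^{-tx^2}=\phi_t(x)+\psi_t(x)$, where the Fourier transform of $\phi_t$ is that of $e^{-tx^2}$ cut off smoothly to a short fixed interval. Finite propagation speed makes the trace of $\phi_t(|\mathcal A|)$ local. The Schwartz seminorms of $\psi_t$ are $O(e^{-c/t})$, so (5.3) bounds the remaining trace.

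The cones and our boundary conditions are scale invariant, and changing the cutoff costs $O(e^{-c/t})$. Hence $k_i(t)-k_i(t')=O(e^{-c/t})$ for $t/2\le t'\le t$. So $k_i(t)=\zeta_i+O(e^{-c/t})$ for constants $\zeta_i$. Put $\zeta=\sum_i\zeta_i$.

Call a positive constant **local** if it has the form $c(g)\lim_\tau\prod_i c(\mathfrak d_i,\tau)$, where $\tau$ is an auxiliary parameter and each factor depends on a single defect.

**Proposition 9.** *There are a constant $\mathsf a$, depending only on the periodic model, and a local constant $C$, such that*
$$\det(A^{\mathsf T}A)=Ce^{\mathsf a\operatorname{Area}(X)}N^{-2\zeta}\big(\operatorname{Det}\mathcal A_{X/N}+O(N^{-\kappa/4})\big).$$

*Proof.* Put $E_1(y)=\int_y^\infty e^{-x}dx/x$, and let $\gamma$ be Euler's constant. The function
$$\operatorname{Log}_T(y)=\log y+E_1(Ty)=-\gamma-\log T+\int_0^T\frac{1-e^{-xy}}x\,dx$$
is entire. Put $\kappa'=\kappa/64$, and take $T=tN^2$ with $N^{-2\kappa'}\le t\le N^{-\kappa'}$.

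*The local part.* The spectrum of $A^{\mathsf T}A$ lies in a fixed interval $[0,C]$. On the Bernstein ellipse of this interval with parameter $1+T^{-1/2}$, we have $\operatorname{Re}y\ge-C'/T$, so $\operatorname{Log}_T=O(\log T)$. Hence polynomials of degree $d$ approximate $\operatorname{Log}_T$ on $[0,C]$ within $O(Te^{-cd/\sqrt T})$.

Up to this error, a diagonal entry of $\operatorname{Log}_T(A^{\mathsf T}A)$ depends only on a ball of radius $O(d)$. Take $d$ to be a small multiple of $N$, and compare with the plane or the models. Since the numbers of half-edges of each type are extensive,
$$\operatorname{Tr}\operatorname{Log}_T(A^{\mathsf T}A)=\mathsf a(T)\operatorname{Area}(X)+\sum_id_i(T)+O(N^{-1}).$$
Here $d_i(T)$ is the convergent sum, over the $i$th model, of the deviations from the bulk values. It depends only on that defect and on $T$.

The two small singular values of $\hat A(k)$ are $|k|+O(|k|^2)$. Therefore
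$$\mathsf a(T)=\int\operatorname{Tr}\operatorname{Log}_T(\hat A^*\hat A)\frac{d^2k}{4\pi^2}=\mathsf a+\frac1{2\pi T}+O(T^{-3/2}).$$

*The low-energy part.* Let $k_0$ be the number of $\lambda_k<1$. It is bounded, by (5.3). Remove these factors by writing
$$\det(A^{\mathsf T}A)=e^{L_N}\prod_{k\le k_0}(\lambda_k^N)^2,\qquad\operatorname{Det}\mathcal A_{X/N}=e^L\prod_{k\le k_0}\lambda_k^2.$$
The numbers $L_N,L$ are defined from the remaining singular values, so they are finite even when there are zero modes. By (5.3) and (6.1), $L$ is bounded. Put
$$\Psi(\lambda)=\sum_{k\le k_0}\operatorname{Log}_t(\lambda_k^2)+\sum_{k>k_0}E_1(t\lambda_k^2).$$
Then $L_N=\operatorname{Tr}\operatorname{Log}_T(A^{\mathsf T}A)-\Psi(\lambda^N)$. Splitting the Mellin integral for the ζ-function at $t$ gives
$$L=\frac{\operatorname{Area}(X)}{2\pi T}-\zeta(\log t+\gamma)-\Psi(\lambda)+O(e^{-c/t}).$$

By Proposition 8, indices with $\lambda_k>N^{2\kappa'}$ contribute less than any power of $N^{-1}$ to either sum $\Psi$. There are $O(N^{8\kappa'})$ other indices. For each of them, $|(\lambda_k^N)^2-\lambda_k^2|\lesssim N^{8\kappa'-\kappa/2}$, and the summand has bounded derivative in $\lambda_k^2$. Thus $\Psi(\lambda^N)-\Psi(\lambda)=O(N^{-\kappa/4})$. We conclude that
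$$L_N-L-\mathsf a\operatorname{Area}(X)+2\zeta\log N=d(T)+O(N^{-\kappa/4}),\tag{6.2}$$
where $d(T)=\sum_i\big(d_i(T)+\zeta_i(\log T+\gamma)\big)$.

*Convergence of $d(T)$.* The left side of (6.2) does not involve $T$. So $d$ oscillates by $O(N^{-\kappa/4})$ on the window $[N^{2-2\kappa'},N^{2-\kappa'}]$, whenever a regular surface with these defects exists at scale $N$.

Fix one surface with these defects, and an integer $m_0$ such that its tips have positions in $m_0^{-1}\Lambda$. Multiplying its charts by any positive integer $N\equiv1\pmod{m_0}$ gives a surface with the same defects, regular at scale $N$. Take such $N$ growing geometrically. The windows overlap and the errors are summable. Hence $d(T)$ has a limit $d(\infty)$, and (6.2) holds with $d(\infty)$ in place of $d(T)$. The constant $C=e^{d(\infty)}$ is local.

Finally, restore the $k_0$ small factors using Proposition 8. ∎

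## 7. The continuum determinant

In this section $X$ is a fixed flat surface, and $S$ has type R exactly at the marked points $v_j$.

For $\epsilon\in\{\pm1\}^n$ with sum zero, extend $S$ to a holomorphic line bundle $L_\epsilon$. At unmarked tips, extend it as a spin bundle. At $v_j$, take $z^{\epsilon_j/2}$ as a local frame. Then
$$L_\epsilon^2=K\Big(-\sum\epsilon_jv_j\Big),\qquad L_\epsilon L_{\epsilon'}^{-1}=\mathcal O\Big(-\tfrac12\sum(\epsilon_j-\epsilon_j')v_j\Big).$$
Hence there is one characteristic $\delta$ such that every $L_\epsilon$ is the spin bundle $\delta$ twisted by $-z_\epsilon$. As $s$ runs over its $4^g$ classes, $\delta$ runs over all characteristics.

**Proposition 10.** *For a local constant $C$,*
$$(\operatorname{Det}\mathcal A)^{1/4}=C\,\mathcal Q(X)F_\delta(X;\mathbf v).$$

*Proof.* Complexifying $i\mathcal A$ gives the self-adjoint operator
$$D(f,\tilde f)=i(2\partial\tilde f,\,2\bar\partial f).$$
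Near $v_j$ write $f\sim a_jz^{-1/2}$ and $\tilde f\sim\tilde a_j\bar z^{-1/2}$. The condition $c\in\mathfrak l$ becomes $\tilde a_j=i\tau a_j$, with a sign $\tau$ independent of $j$.

Define $D_\epsilon$ instead by the conditions $a_j=0$ for $\epsilon_j=1$ and $\tilde a_j=0$ for $\epsilon_j=-1$. These conditions decouple $f$ from $\tilde f$, and they are also scale invariant.

In a holomorphic frame of $L_\epsilon$ and a uniformizing coordinate, the first component of any element of the domain of $D_\epsilon$ is locally square integrable. A cutoff argument then shows that its $\bar\partial$-derivative has no mass at the tips. The same applies to $\overline{\tilde f}$ and $L_{-\epsilon}=KL_\epsilon^{-1}$. Thus $D_\epsilon$ is invertible exactly when $H^0(L_\epsilon)=0$, that is, when $\theta[\delta](z_\epsilon)\ne0$. Its inverse is then given by the Szegő kernel of $L_\epsilon$ and its adjoint.

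**Step 1.** We show that
$$(\operatorname{Det}D)^{1/2}=2^{-n/2}\sum_\epsilon(\operatorname{Det}D_\epsilon)^{1/2}.\tag{7.1}$$

First suppose $D$ is invertible. Then no nonzero holomorphic section has all $a_j=0$. By Riemann–Roch and Serre duality, the sections with unrestricted $a_j$ form a space of dimension $n/2$. Some $n/2$ of the coefficients $a_j$ are coordinates on it. Put $\epsilon_j=1$ at exactly those points. Then $D_\epsilon$ is invertible. Consequently, if no $D_\epsilon$ is invertible, both sides of (7.1) vanish.

Now fix an invertible $D_\epsilon$. Define boundary values
$$(\gamma_0,\gamma_1)_j=\begin{cases}(a_j,\,i\tilde a_j),&\epsilon_j=1,\\(\tilde a_j,\,ia_j),&\epsilon_j=-1.\end{cases}$$
Green's form is a real multiple of $\gamma_1\cdot\overline{\gamma_0'}-\gamma_0\cdot\overline{\gamma_1'}$. The operator $D_\epsilon$ is given by $\gamma_0=0$. The operator $D$ is given by $\gamma_1=\Theta\gamma_0$, where $\Theta=-\tau\operatorname{diag}(\epsilon_j)$.

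Define the Weyl matrix by $\gamma_1=\mathcal M(\lambda)\gamma_0$ on solutions of the eigenvalue equation with parameter $\lambda$. Krein's formula gives
$$\operatorname{Tr}\big((D-\lambda)^{-1}-(D_\epsilon-\lambda)^{-1}\big)=-\partial_\lambda\log\det(\Theta-\mathcal M(\lambda)).$$
Differentiating twice in $\mu^2$ shows that
$$\log\det{}_\zeta(D^2+\mu^2)-\log\det{}_\zeta(D_\epsilon^2+\mu^2)-\log|\det(\Theta-\mathcal M(i\mu))|^2\tag{7.2}$$
is affine in $\mu^2$.

By (6.1), as $\mu\to\infty$ each of the first two logarithms has the form
$$\tfrac{\operatorname{Area}}{2\pi}\mu^2(1-\log\mu^2)+\text{const}\cdot\log\mu+o(1),$$
with no constant term. On the plane, $e^{-\mu r}(z^{-1/2},-\bar z^{-1/2})$ solves the eigenvalue equation with $\lambda=i\mu$. Cutting it off and correcting with the resolvent gives $\mathcal M(i\mu)\to-i\,\mathrm{Id}$. So (7.2) is identically $-\log2^n$. Letting $\mu\to0$,
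$$(\operatorname{Det}D/\operatorname{Det}D_\epsilon)^{1/2}=2^{-n/2}|\det(\Theta-\mathcal M(0))|.$$

If $\epsilon'$ differs from $\epsilon$ on a set $\mathsf I$, then $D_{\epsilon'}$ is given by $\gamma_1=0$ on $\mathsf I$ and $\gamma_0=0$ elsewhere. The same argument gives
$$(\operatorname{Det}D_{\epsilon'}/\operatorname{Det}D_\epsilon)^{1/2}=|\det\mathcal M(0)_{\mathsf I\mathsf I}|.$$

At $\lambda=0$ the equations for $f$ and $\tilde f$ decouple. Ordering the points by the sign of $\epsilon_j$, the Hermitian matrix $\mathcal M(0)$ therefore has the form $\begin{pmatrix}0&\mathsf S^*\\ \mathsf S&0\end{pmatrix}$. By Cauchy–Binet,
$$|\det(\Theta-\mathcal M(0))|=\det(1+\mathsf S^*\mathsf S)=\sum_{\mathsf I}|\det\mathcal M(0)_{\mathsf I\mathsf I}|.$$
Only sets $\mathsf I$ with equally many points of each sign contribute. This proves (7.1).

**Step 2.** We show that, for a local constant $C$ independent of $\epsilon$,
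$$(\operatorname{Det}D_\epsilon)^{1/2}=C\,\mathcal Q(X)^2|\theta[\delta](z_\epsilon)|^2\prod_{i<j}|E(v_i,v_j)|^{\epsilon_i\epsilon_j/2}.\tag{7.3}$$
We may assume that $D_\epsilon$ is invertible, since otherwise both sides vanish.

The metric of $S$, viewed on $L_\epsilon$, has the form in (C) with the singular function
$$\varphi=\tfrac12\sum_j\epsilon_j\,\mathsf g(\cdot,v_j),\qquad\mathsf g(x,y)=\log|E(x,y)|-\pi Q\Big(\int_y^x\omega\Big).$$
Round the tips at scale $r$. Also replace each term $\log|z-v_j|$ by a fixed radial smoothing at scale $r$. Let $\varphi_r$ and $D_{\epsilon,r}$ be the resulting smooth objects. Integration by parts and the mean value property give
$$-\frac1{2\pi}\int|\nabla\varphi_r|^2=\frac n4(\log r+\text{const})+\frac12\sum_{i<j}\epsilon_i\epsilon_j\,\mathsf g(v_i,v_j).$$
Since $\sum\epsilon_j=0$, the terms involving $Q$ add up to $2\pi Q(z_\epsilon)$. This cancels the Gaussian factor in $\|\theta\|^2$. Hence (1.2) proves (7.3) for $D_{\epsilon,r}$, up to $c_g$ and a product of factors each depending only on $r$ and one tip.

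It remains to let $r\to0$. Relative to fixed smooth metrics, the off-diagonal block of $D_{\epsilon,r}^{-1}$ is unitarily equivalent to an operator with kernel
$$m_r(x)\,\mathcal S(x,y)\,m_r'(y).$$
Here the Szegő kernel $\mathcal S=O(|x-y|^{-1})$ does not depend on $r$. The weights converge pointwise to those for $D_\epsilon^{-1}$. In a uniformizer $w$, they obey the following bounds uniformly in $r$:

* At an unmarked tip, both are $O(1+|w|^{(\beta-1)/2})$. This lies in $L^p$ for some $p>4$.
* At a marked tip, one is bounded and the other is $O(|w|^{-1/2})$, which lies in $L^3$.

Thus the weights are locally dominated in $L^p$ and $L^{p'}$ with $1/p+1/p'<1/2$. By Hölder's and Young's inequalities, the part of the kernel with $|x-y|<\rho$ has operator norm $O(\rho^c)$. The rest has Hilbert–Schmidt norm $O(1/\rho)$ and converges in that norm by dominated convergence.

So the inverses converge in operator norm, and the eigenvalues satisfy a polynomial lower bound like (5.3), uniformly in $r$. The proof of (6.1) now applies to $D_{\epsilon,r}$, with local terms $k_i(t,r)$. The remainder is uniformly $O(e^{-c/t})$ and converges as $r\to0$. Dominated convergence in the Mellin integral gives
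$$\log\operatorname{Det}D_{\epsilon,r}-\log\operatorname{Det}D_\epsilon=\sum_il_i(r)+o(1),$$
where $l_i$ depends only on $\beta_i$ or on $\epsilon_i$. Each sign occurs $n/2$ times, so the sum does not depend on $\epsilon$. This proves (7.3).

Combining (7.1) and (7.3) proves the proposition. ∎

The functions $\theta[\delta]$ have no common zero, so at every configuration some $F_\delta$ is positive. Rescaling $X$ in Proposition 10 then gives $-\zeta/2=\nu-n/8$.

Combining (3.4) with Propositions 9 and 10, we obtain the asymptotics of each sector:
$$|Z_s|=C_{\mathfrak d}\prod_jC_{v_j}\;e^{\mathsf f\operatorname{Area}(X)}N^{\nu-n/8}\Big(\mathcal Q(X/N)F_\delta(X/N;\mathbf v/N)+O(N^{-\kappa/16})\Big).\tag{7.4}$$

The factorization of the constant needs a word. The constant is local, so it has the form $c(g)\lim_\tau\prod_ic(\mathfrak d_i,\tau)$. Consider a torus with two copies of one marked defect and no other defects. It shows that the factor of each marked defect converges separately. We call its limit $C_v$. It does not depend on the surface or on the other defects.

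## 8. Signs, and the proof of the main results

The functions $\mathcal Q$ and $F_\delta$ are continuous under convergence of surfaces. By (2.1) and (7.4), Theorem 1 reduces to the following statement.

**Proposition 11.** *In the setting of Theorem 1, if $F_\delta(X;\mathbf v)>0$, then the corresponding $Z_s$ is positive for large $N$.*

*Proof.* **Step 1: moving a spin across one edge.** Let $n\ge2$, and let an edge $e$ separate $v_1$ from a face $v_1'$. Let $s'$ be $s$ reversed on $e$. Write $W_s=W^0+x_eW^1$, so that $W_{s'}=W^0-x_eW^1$. Keeping $s$ and replacing $x_e$ by $x_e/2$ gives
$$W''=\tfrac14(3W_s+W_{s'}).$$

These three quantities belong to three marked defects with a common tip and the same bundle $S$. By (7.4), their absolute values are
$$K_N(CF_\delta+o(1)),\qquad K_N(C'F_\delta+o(1)),\qquad K_N(C''F_\delta+o(1)).$$
Here $K_N$ is a common factor, and $C,C',C''>0$ depend only on the $\Gamma$-orbit of $(v_1,e)$. At most one sign $\tau$ satisfies $|3C+\tau C'|=4C''$. Therefore
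$$W_{s'}=\tau\,\frac{C'}C\,W_s+o(K_N),\tag{8.1}$$
with $\tau$ independent of the surface, of $s$ and of the other spins.

To find $\tau$, use tori converging to the square torus, with $n=2$. As the two points approach each other, the four numbers $F_\delta$ become proportional to $0,1,1,2^{1/4}$. Fix the points close enough that no signed sum $\sum\pm F_\delta$ vanishes. Then $|\sum_sW_s|\gtrsim K_N$. Both $\sum_sW_s$ and $\sum_sW_{s'}$ are positive, by (2.1) and Griffiths' inequality. Summing (8.1) gives $\tau=1$.

**Step 2: the case $n\ge2$.** Consider the pairs $(\mathbf v,S)$, where $\mathbf v$ consists of distinct points of $X$ away from the unmarked tips, and $S$ has type R exactly at $\mathbf v$. They form a $4^g$-sheeted cover of the configuration space. Moving $v_1$ around a cycle twists $S$ by the dual class, so this cover is a connected complex manifold.

The set where $F_\delta=0$ is given locally by the holomorphic equations $\theta[\delta](z_\epsilon)=0$ for all $\epsilon$. It is a proper analytic subset, so its complement is connected.

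Any two sectors over $\mathbf v$ with $F_\delta>0$ are therefore joined by a path along which $F_\delta$ is bounded below. Approximate this path on $X_N$ by moves of one spin across one edge. By (8.1), for large $N$ none of these moves changes the sign of $W_s$. Thus all sectors with $F_\delta>0$ have the same sign. The other sectors are negligible by (7.4), and the total $Z(X_N;\mathbf v^N)$ is positive. The common sign is therefore $+$.

**Step 3: $n=0$ on a torus.** For a homology class $\alpha$ modulo 2, put
$$w_\alpha=\sum_{[P]=\alpha}\prod_{e\in P}x_e.$$
Up to a common factor, this is the partition function with couplings reversed along a representative of $\alpha$. The high-temperature expansion gives $w_\alpha\le w_0$.

Label the sectors so that $W_1$ is the odd one. It is negligible by (7.4). For $\{i,j,k\}=\{2,3,4\}$, Lemma 3 and Fourier inversion give a class $\alpha$ with
$$|W_1+W_i-W_j-W_k|\le4w_\alpha\le4w_0=W_1+W_i+W_j+W_k.$$
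Hence $W_1+W_i\ge0$. The three even theta constants are nonzero, so $W_i>0$ for large $N$. Theorem 1 is now proved for tori.

**Step 4: $n=0$ in general.** Pass to a subsequence along which the signs $\tau_\delta$ of the sectors with $\theta[\delta](0)\ne0$ are constant. Put
$$\varrho=\frac{\sum_\delta|\theta[\delta](0)|}{\sum_\delta\tau_\delta|\theta[\delta](0)|}\in[1,\infty].$$
The denominator is nonnegative because the partition function is positive.

Place two spins $v,v'$, of fixed $\Gamma$-types, at distance $dN+O(1)$ near the centre of a Euclidean disc of radius $cN$ in $X_N$. As $d\to0$, we have $d^{1/4}F_\delta\to|\theta[\delta](0)|$. So Step 2 and (7.4) give
$$\lim_{d\to0}\lim_{N\to\infty}(dN)^{1/4}\,\mathbb E_{X_N}[\sigma_v\sigma_{v'}]=C_vC_{v'}\,\varrho.$$
By (1.1), this limit is unchanged if the same disc is placed in a torus. There it equals $C_vC_{v'}$, by Step 3. Hence $\varrho=1$, and every $\tau_\delta$ equals $1$. ∎

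This completes the proof of Theorem 1.

*Proof of Corollary 2.* Place the spins in tori that converge, after rescaling by $N$, to the square torus of side $L$. By (1.1), the torus and plane correlations differ by a factor $1+O(L^{-c})$, uniformly in large $N$. Apply Theorem 1 and let $L\to\infty$. Then $|E(z_i,z_j)|\to|z_i-z_j|$ and $z_\epsilon\to0$, which gives the stated formula. ∎
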